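\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{questintro}[thmintro]{Question}
\newcommand{\dx}{\hat d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}

\title[QI-rigidity of sparse random quotients]{Sparse random quotients of acylindrically hyperbolic groups are quasi-isometrically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that random relators force quasi-isometric rigidity, even if the group one starts from has none. Let $G$ be any finitely presented acylindrically hyperbolic group, and kill an infinite, sufficiently sparse sequence of independent random words. With probability close to one, every self-quasi-isometry of the quotient is at finite distance from a left multiplication, and every finitely generated group quasi-isometric to the quotient is weakly commensurable with it. For finitely many relators, we prove the first conclusion for all quasi-isometries with prescribed constants.

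It follows that quasi-isometric rigidity is generic, in the sense of Baire, among limits of non-elementary hyperbolic groups with trivial finite radical. We also obtain continuum many rigid simple quotients of every $G$ as above, and continuum many rigid torsion groups with property (T).
\end{abstract}

\maketitle

\section*{Introduction}
A finitely generated group is as rigid as it can be when each of its quasi-isometries is close to a left multiplication. The classical examples are highly structured: extended mapping class groups \cite{BKMM}, or maximal non-arithmetic non-uniform lattices in rank one Lie groups other than $\mathrm{SL}_2(\mathbb R)$ \cite{Sch95}. Mangioni added random quotients of mapping class groups to this list \cite{Man}. In his proof the rigidity is inherited. Quasi-isometries permute the Dehn twist flats, Ivanov's theorem does the rest, and the random relators only have to stay out of the way.

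Random quotients make sense for every acylindrically hyperbolic group, and they are again acylindrically hyperbolic \cite{ABMNR}. One would therefore like to know whether their rigidity comes from surfaces or from randomness. We prove that randomness is enough.

Call a probability measure $\mu$ on a group $G$ \emph{admissible} if it is symmetric and its support $S$ is a finite generating set. The $n$th step of the associated random walk has law $\mu^{*n}$. If $N_n$ is the normal closure of $k$ independent elements with this law, then $G/N_n$ is a \emph{random quotient}. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $n\to\infty$. All quotients of $G$ carry the word metric given by $S$.

\subsection*{Rigidity results}
An \emph{$L$-quasi-isometry} is an $(L,L)$-quasi-isometric embedding with $L$-dense image. A group is \emph{ICC} if all its non-trivial conjugacy classes are infinite. We say that an infinite, finitely generated group $Q$ is \emph{strongly rigid} if it is ICC and, for every $L$, there is $R$ such that every $L$-quasi-isometry $Q\to Q$ is within distance $R$ of a left multiplication. Two groups are \emph{weakly commensurable} if they become isomorphic after passing to finite-index subgroups and then to quotients by finite normal subgroups.

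\begin{thmintro}[Quasi-isometric rigidity]\label{thmintro:sparse}
Let $G$ be a finitely presented acylindrically hyperbolic group, and let $\mu$ be admissible. There is a function $\Phi\colon\mathbb N\to\mathbb N$ with the following property. Let $n_{j+1}\ge\Phi(n_j)$ for all $j\ge1$, let $r_1,r_2,\dots$ be independent with laws $\mu^{*n_1},\mu^{*n_2},\dots$, and set $Q=G/\ncl{r_1,r_2,\dots}$. With probability tending to $1$ as $n_1\to\infty$, the group $Q$ is infinite and:
\begin{enumerate}
\item Every quasi-isometry $Q\to Q$ is at finite distance from a left multiplication.
\item Every finitely generated group quasi-isometric to $Q$ is weakly commensurable with $Q$.
\item If $G$ has no non-trivial finite normal subgroup, then $Q$ is strongly rigid, and the natural maps from $Q$ to its automorphism group $\Aut(Q)$, its abstract commensurator $\Comm(Q)$, and its quasi-isometry group $\QI(Q)$ are isomorphisms.
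\end{enumerate}
\end{thmintro}

Nothing is assumed about the quasi-isometries of $G$. The theorem covers all non-elementary hyperbolic groups, all non-cyclic right-angled Artin groups that are not direct products, and $\mathrm{Out}(F_m)$ for $m\ge2$. It rests on the following statement about finitely many relators.

\begin{thmintro}[Rigidity for prescribed constants]\label{thmintro:few}
Let $G$ be a finitely presented acylindrically hyperbolic group with no non-trivial finite normal subgroup, and let $\mu$ be admissible. For every $L$ there is $R$ such that, for every $k\ge1$, a.a.s.\ every $L$-quasi-isometry of $G/N_n$ is within distance $R$ of a left multiplication.
\end{thmintro}

Here $L$ is fixed before $n$. Thus Theorem~\ref{thmintro:few} does not contain the result of \cite{Man}, which treats all $L$ at once for mapping class groups. This is also why Theorem~\ref{thmintro:sparse} uses infinitely many relators. The function $\Phi$ comes from a compactness argument and is not explicit.

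\subsection*{Generic groups}
A \emph{marked group} is a group with an ordered generating tuple, whose size we fix. Two marked groups are close if they satisfy the same relations up to a large length, and this makes the set of marked groups a compact metrisable space. Let $\mathcal{AH}_0$ be the set of marked groups that are finitely presented, acylindrically hyperbolic, and have no non-trivial finite normal subgroup. Let $\mathcal H_0$ be the set of hyperbolic groups in $\mathcal{AH}_0$.

\begin{thmintro}[Rigidity is generic]\label{thmintro:generic}
Strongly rigid groups form a comeagre subset of the closure of $\mathcal H_0$, and also of the closure of $\mathcal{AH}_0$.
\end{thmintro}

Rigidity can therefore be combined with any other generic property.

\begin{corintro}\label{corintro:examples}
\begin{enumerate}
\item Every finitely presented acylindrically hyperbolic group has $2^{\aleph_0}$ pairwise non-quasi-isometric quotients that are simple and strongly rigid.
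\item There are $2^{\aleph_0}$ pairwise non-quasi-isometric strongly rigid torsion groups with property (T).
\end{enumerate}
\end{corintro}

\subsection*{Sketch of proofs}
\subsubsection*{Recovering the relators}
Each conjugate of a relator translates a periodic path in $G$, which we call a \emph{line}. When $n$ is much larger than $L$, an $L$-quasi-isometry of $G/N_n$ lifts to a quasi-isometry $F$ of $G$ that normalises $N_n$. Two applications of a Greendlinger lemma show that $F$ permutes the lines. Acylindricity then shows that $F$ sends most points of a line very close to the corresponding line.

\subsubsection*{Combinatorial rigidity}
A relator gives $n$ lines through each point $x$. Follow each of them for $t$ steps in both directions, with $t$ chosen so that about $n^{3/4}$ endpoints are typical. This gives a random graph with $n$ edges on about $n^{3/4}$ vertices. The restriction of $F$ to the vertices is described by far fewer than $n$ bits, yet it must respect almost all the edges. A union bound over all possible restrictions shows that $F$ agrees with a single left multiplication on most lines through $x$. Adjacent points share many lines, so this multiplication does not depend on $x$.

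\subsubsection*{Passing to the limit}
For fixed $L$, rigidity under $L$-quasi-isometries is an open condition at every ICC marked group. Hence it survives the addition of much longer relators, and we can treat one value of $L$ at a time.

\subsection*{Comparison with earlier work}
Isomorphism rigidity of random quotients of free groups was proved by Kapovich, Schupp, and Shpilrain for one relator \cite{KSS}; see \cite{Kap} for several relators. Bowditch used relator loops to distinguish continuum many quasi-isometry types \cite{Bow}. Minasyan, Osin, and Witzel showed that such diversity is a general feature of spaces of marked groups \cite{MOW}, whose generic properties were first studied by Champetier \cite{Cha}. These results on diversity tell groups apart, but do not describe the quasi-isometries of any one of them. To our knowledge, neither Theorem~\ref{thmintro:generic} nor the existence of a strongly rigid torsion group was known.

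Several of our tools have precedents. Lifting to a cover is the first step in \cite{Man}, and is also central to the local-to-global rigidity of de la Salle and Tessera \cite{dlST}. Rigidity of line patterns goes back to Schwartz \cite{Sch97} for hyperbolic manifolds and to Cashen and Macura \cite{CM} for free groups. Their methods use the particular geometry of those groups. We replace it with a count in the spirit of the asymmetry of random graphs \cite{ER}. Lemma~\ref{lem:track} is a variant of an estimate of Mathieu and Sisto \cite[Section 10]{MS}, and small cancellation for random walks appears in \cite{MT21,ABMNR}; we prove the versions we need. Iterated random quotients at sparse scales were introduced by Gromov \cite{Gro}.

\subsection*{Outline of the paper}
Section~\ref{sec:setting} collects background, and Section~\ref{sec:lines} describes the geometry of the lines. In Section~\ref{sec:lift} we show that quasi-isometries permute them. Section~\ref{sec:comb} contains the counting argument and proves Theorem~\ref{thmintro:few}. Theorem~\ref{thmintro:sparse} is proved in Section~\ref{sec:limit}, and Theorem~\ref{thmintro:generic} and Corollary~\ref{corintro:examples} in Section~\ref{sec:generic}. Section~\ref{sec:questions} asks two questions.

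\section{Setting}\label{sec:setting}

\begin{conv}
Until the end of Section~\ref{sec:comb}, $G$ and $\mu$ are as in Theorem~\ref{thmintro:few}, the number $k$ is fixed, $N=N_n$, and $Q=G/N$. We always take $n$ large. Constants in $O(\cdot)$ may depend on everything fixed before $n$, but not on $n$ or on the quasi-isometry under consideration.
\end{conv}

Let $\Gamma$ be the Cayley graph of $G$ with respect to $S$, with metric $d$. Write $|g|=d(1,g)$ and $B(\rho)=\{g:|g|\le\rho\}$. With $b=|S|+1$ we have $|B(\rho)|\le b^\rho$.

\subsection{Background}
By \cite[Theorem 1.2]{Osi16}, there is a generating set $\mathcal S\supseteq S$ whose Cayley graph $X$ is hyperbolic, and such that the action of $G$ on $X$ is non-elementary and acylindrical. We write $\dx$ for the metric of $X$, so that $\dx\le d$. \emph{Geodesics} are taken in $X$. We use acylindricity in this form: for each $\eps$ there is $R$ such that, if $\dx(1,y)\ge R$, then only finitely many elements move both $1$ and $y$ by at most $\eps$ in $X$.

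Since $G$ has no non-trivial finite normal subgroup, it is ICC and not inner amenable \cite[Theorem 8.14]{DGO}. Moreover, there are loxodromic elements $y_1,y_2$ with $\langle y_1\rangle\cap\langle y_2\rangle=\{1\}$, such that every element commuting with a non-trivial power of $y_a$ lies in $\langle y_a\rangle$; see \cite[Lemma 5.6]{Hul} and \cite[Corollary 6.6]{DGO}. Both cyclic subgroups are Morse in $\Gamma$ \cite{Sis}.

Let $w_m$ have law $\mu^{*m}$. We use three facts about it.

First, neither the regular representation nor the conjugation representation on $\ell^2(G-\{1\})$ has almost invariant vectors. The Markov operators of $\mu$ on these spaces are self-adjoint and preserve positivity, so they have norm at most some $\kappa\in(0,1)$. Hence
\begin{equation}\label{eq:gap}
\Prob(w_m=v)\le\kappa^m\quad\text{and}\quad\Prob(w_m^{-1}uw_m=v)\le\kappa^m\qquad\text{for all }v\text{ and all }u\ne1.
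\end{equation}
Second, by the Shannon theorem \cite{KV}, there is a constant $h$ such that
\begin{equation}\label{eq:shannon}
-\tfrac1m\log\mu^{*m}(w_m)\longrightarrow h\quad\text{in probability},
\end{equation}
and $h>0$ by \eqref{eq:gap}. Third, by \cite[Theorem 1.2]{MT18}, there is $C_0\ge1$ with
\begin{equation}\label{eq:drift}
\Prob\big(\dx(1,w_m)\le m/C_0\big)\le C_0e^{-m/C_0}.
\end{equation}

\subsection{A tracking lemma}
Two efficient paths that make the same progress in $X$ must come close in $\Gamma$.

\begin{lem}\label{lem:track}
For every $\lambda\ge1$ there is $D=D(\lambda)$ with the following property. Let $p,q$ be paths in $\Gamma$, let $q_\pm$ be the endpoints of $q$, and suppose that $\ell=\dx(q_-,q_+)\ge D$. Assume that both paths have length at most $\lambda\ell$, and that a geodesic $\sigma$ joining the endpoints of $p$ passes within $\ell/10$ of both $q_-$ and $q_+$. Then $d(p,q)\le D$.
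\end{lem}

\begin{proof}
Parametrise $\sigma$ by arc length, and let $\pi(x)$ be the parameter of a point of $\sigma$ closest to $x$. By hyperbolicity there is $E\ge1$, depending only on $X$, such that $\pi$ changes by at most $E$ along an edge, and such that $|\pi(x)-\pi(y)|\ge2E$ implies $\dx(x,\sigma)\le\dx(x,y)+E$.

Orient $q$ so that $\pi(q_+)\ge\pi(q_-)+8\ell/10$, and set $M=\lfloor\ell/4E\rfloor$. For $0\le a\le M$, let $t_a$ and $t'_a$ be the first times at which $\pi\circ p$ and $\pi\circ q$ are at least $\pi(q_-)+3Ea$. They exceed this value by at most $E$. Put $T_a=t_a+t'_a$. For $\ell$ large we have $T_M-T_0\le2\lambda\ell\le10\lambda EM$. So at least $M/2$ indices $a$ satisfy $T_{a+1}-T_a\le20\lambda E$; call them \emph{good}. For good $a$, the points $p(t_a)$ and $q(t'_a)$ are within $\eps=23\lambda E$ of $\sigma$ and of each other in $X$.

Let $R$ be the acylindricity constant for $2\eps$, and let $w=\lceil R+2\eps\rceil$. For $\ell$ large, listing every $w$th good index gives at least $M/4w$ consecutive pairs. One such pair $a<a'$ has $T_{a'}-T_a\le40\lambda Ew$. Set
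$$y=p(t_a)^{-1}p(t_{a'}),\qquad y'=q(t'_a)^{-1}q(t'_{a'}),\qquad g=p(t_a)^{-1}q(t'_a).$$
Then $y,y'\in B(40\lambda Ew)$ and $\dx(1,y)\ge3Ew-E-2\eps\ge R$. Also $\dx(1,g)\le\eps$ and $\dx(y,gy')\le\eps$. If $g$ and $g_0$ satisfy the last two inequalities for the same $y,y'$, then $gg_0^{-1}$ moves $1$ and $y$ by at most $2\eps$. Hence $g$ belongs to a finite set that depends only on $\lambda$, and this bounds $d(p,q)\le|g|$.
\end{proof}

\section{Random lines}\label{sec:lines}
Write the relators as $r_c=s^c_1\cdots s^c_n$ for $1\le c\le k$. The \emph{steps} $s^c_i$ are independent with law $\mu$, and their lower index is read modulo $n$. Define $\gamma_c\colon\Z\to G$ by $\gamma_c(0)=1$ and $\gamma_c(i)=\gamma_c(i-1)s^c_i$. Thus $\gamma_c(i+n)=r_c\gamma_c(i)$.

A \emph{line} is a path $\alpha=g\gamma_c$, and its \emph{period} is $gr_cg^{-1}$. We identify $g\gamma_c$ with $g'\gamma_{c'}$ exactly when $c=c'$ and $g^{-1}g'\in\langle r_c\rangle$. So the parameter of a line is defined up to adding a multiple of $n$, and the stabiliser of a line is generated by its period. We write $\alpha[i,j]$ for the segment between the parameters $i$ and $j$, and put $\gamma_c(i,j)=\gamma_c(i)^{-1}\gamma_c(j)$. If $|i-j|\le n$, this element has law $\mu^{*|i-j|}$.

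\subsection{Lines are quasigeodesics}

\begin{lem}\label{lem:qg}
There is $C\ge C_0$ such that a.a.s.\ every line $\alpha$ satisfies
\begin{equation}\label{eq:qg}
\dx(\alpha(i),\alpha(j))\ge|i-j|/C-C\log n\qquad\text{for all }i,j\in\Z.
\end{equation}
Moreover, each segment of a line is at Hausdorff distance $O(\log n)$ in $X$ from any geodesic with the same endpoints.
\end{lem}

\begin{proof}
By \eqref{eq:drift} and a union bound, such an inequality holds a.a.s.\ for all pairs with $|i-j|\le n$. Divide both the metric and the parameter by $\log n$. The line becomes an $(n/\log n)$-local quasigeodesic with fixed constants, in a space with bounded hyperbolicity constant. Now apply the local-to-global principle and the Morse lemma \cite[Chapter 3]{CDP}, and scale back.
\end{proof}

We fix this $C$. Most positions behave better than \eqref{eq:qg} suggests. Call $i\in\Z$ \emph{regular} if
$$\dx(\gamma_1(j),\gamma_1(j'))\ge|j-j'|/C-\sqrt{\log n}$$
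for all $j,j'$ within $(\log n)^2$ of $i$. This depends only on $i$ modulo $n$. By \eqref{eq:drift}, a given $i$ fails to be regular with probability $O((\log n)^4e^{-\sqrt{\log n}})$, which tends to $0$.

\subsection{Overlaps}
An \emph{arc} is a triple $(c,i,j)$ with $|i-j|\le n/10$. It \emph{uses} the $|i-j|$ steps of $\gamma_c$ between $i$ and $j$, and its \emph{value} is $\gamma_c(i,j)$. Two arcs $(c,i,j)$ and $(c',i',j')$ are \emph{$m$-close} if $c=c'$ and $|i-i'|,|j-j'|\le m$, after possibly exchanging $i'$ with $j'$ and adding the same multiple of $n$ to both.

\begin{lem}\label{lem:fresh}
Let $T\subseteq G\times G$ have at most $\Delta$ points in each row and each column. Consider two arcs that are not $m$-close, one of which uses at least $m$ steps. The pair of their values lies in $T$ with probability at most $\Delta\kappa^m$.
\end{lem}

\begin{proof}
One of the arcs uses $m$ consecutive steps that the other does not use. Condition on all remaining steps. One value is then fixed, and the other has the form $uwv$ with $u,v$ fixed and $w$ of law $\mu^{*m}$. Apply \eqref{eq:gap}.
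\end{proof}

\begin{lem}[Overlaps are short]\label{lem:overlap}
For every $\eta\in(0,1)$ the following holds a.a.s. Let $\alpha,\beta$ be lines. If $\alpha(i)$ and $\alpha(i')$ are within $\sqrt n$ of $\beta$ in $X$, and $i'-i\ge\eta n$, then $\alpha=\beta$.
\end{lem}

\begin{proof}
We may take $\alpha=\gamma_c$ and $\beta=g\gamma_{c'}$. By Lemma~\ref{lem:qg}, the whole segment $\alpha[i,i']$ is $O(\sqrt n)$-close to $\beta$. So there is a segment $p$ of $\beta$, of length at most $2Cn$, such that $\alpha[i,i+\lceil\eta n\rceil]$ is $O(\sqrt n)$-close to a geodesic joining the endpoints of $p$.

Let $e=\lfloor\eta n/100C\rfloor$. For $a=1,2,3$, apply Lemma~\ref{lem:track} to $p$ and the segment $\alpha[i+(2a-2)e,\,i+(2a-1)e]$. We get a constant $D$, independent of $n$, and parameters $i_a,j_a$ with
$$d(\alpha(i_a),\beta(j_a))\le D,\qquad e\le i_{a+1}-i_a\le3e.$$
By \eqref{eq:qg}, $|j_{a+1}-j_a|\le n/10$. Moreover $\gamma_c(i_a,i_{a+1})\in B(D)\,\gamma_{c'}(j_a,j_{a+1})\,B(D)$.

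Let $m=\lceil\sqrt n\rceil$. Up to periodicity there are $O(n^4)$ pairs of arcs. By Lemma~\ref{lem:fresh} with $\Delta=b^{2D}$ and a union bound, we may assume that any two arcs whose values are related in this way, one of which uses at least $e$ steps, are $m$-close. So $c=c'$. Modulo $n$, the parameter $j_2$ is within $m$ of one of $i_1,i_2$, and also of one of $i_2,i_3$. Hence it is within $m$ of $i_2$. After multiplying $g$ on the right by a power of $r_c$, we get $|j_a-i_a|\le m$ for $a=1,2$.

The elements $u_a=\gamma_c(i_a)^{-1}g\gamma_c(i_a)$, for $a=1,2$, now lie in $B(D+m)$. They satisfy $u_2=w^{-1}u_1w$, where $w=\gamma_c(i_1,i_2)$. By \eqref{eq:gap}, the probability that such a relation holds for some arc using at least $e$ steps and some non-trivial $u_1,u_2\in B(D+m)$ is $O(n^2b^{2(D+m)}\kappa^e)$. This tends to $0$. So a.a.s.\ $g=1$.
\end{proof}

\subsection{The kernel}
We use Olshanskii's Greendlinger lemma \cite[Lemma 6.6]{Ols}, in the form given by Osin for arbitrary hyperbolic Cayley graphs \cite[Lemma 4.4]{Osi10}. We only need it for geodesic words. Words are in the alphabet $\mathcal S$, and $\|\cdot\|$ denotes their length.

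\begin{thm}[Olshanskii, Osin]\label{thm:OO}
For every $\nu\in(0,1/16]$ there are $\eps_0,\rho_0>0$ with the following property. Let $\mathcal R$ be a set of geodesic words of length at least $\rho_0$, closed under cyclic shifts and inversion. Suppose that, whenever $U,U'$ are prefixes of $R,R'\in\mathcal R$ and $U'=YUZ$ in $G$ with $\|Y\|,\|Z\|\le\eps_0$, either $YRY^{-1}=R'$ in $G$ or $\|U\|,\|U'\|<\nu\|R\|$.

Then every geodesic word representing a non-trivial element of $\ncl{\mathcal R}$ has a subword equal in $G$ to $YUZ$, where $\|Y\|,\|Z\|\le\eps_0$ and $U$ is a prefix of some $R\in\mathcal R$ with $\|U\|>(1-13\nu)\|R\|$.
\end{thm}

\begin{lem}\label{lem:green}
For every $\eta\in(0,1)$ the following holds a.a.s. For all $u\in N-\{1\}$ and $x\in G$, every geodesic from $x$ to $ux$ contains a segment $\beta[j,j+\lceil(1-\eta)n\rceil]$ of some line $\beta$ in its $O(\log n)$-neighbourhood. In particular, a.a.s.
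\begin{equation}\label{eq:inj}
d(x,ux)\ge\dx(x,ux)\ge n/3C\qquad\text{for all }u\in N-\{1\},\ x\in G.
\end{equation}
\end{lem}

\begin{proof}
Let $R_c$ be a geodesic word representing a $\dx$-shortest conjugate of $r_c$. Let $\mathcal R$ consist of the cyclic shifts of the words $R_c^{\pm1}$; all of them are geodesic. By \eqref{eq:qg}, the stable translation length of $r_c$ is at least $n/C$, so $n/C\le\|R_c\|\le n$. Let $\Lambda_c$ be an $r_c$-invariant path in $X$ labelled by the powers of $R_c$. It is a $\|R_c\|$-local geodesic, hence a uniform quasigeodesic, and so it lies at Hausdorff distance $O(\log n)$ from $\gamma_c$. Call $g\Lambda_c$ the \emph{axis} of $g\gamma_c$.

We check the hypothesis of Theorem~\ref{thm:OO} for $\nu=\eta/30C$. If $U$ or $U'$ has length at least $\nu\|R\|$, then they label segments of two axes, of length at least $\nu n/C-2\eps_0$, whose endpoints are $\eps_0$-close. By Lemma~\ref{lem:overlap} the two lines coincide. The segments therefore lie on one axis, and they run in the same direction. Reading $R$ and $R'$ from their initial points gives the same translation of this axis, which means that $YRY^{-1}=R'$.

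By Theorem~\ref{thm:OO}, a geodesic from $x$ to $ux$ passes $O(\log n)$-close to two points $\beta(j),\beta(j')$ of a line, with $\dx(\beta(j+n),\beta(j'))\le13\nu n+O(\log n)$. By \eqref{eq:qg} we have $j'\ge j+\lceil(1-\eta)n\rceil$, and Lemma~\ref{lem:qg} deals with the intermediate points. Taking $\eta=1/2$ gives \eqref{eq:inj}.
\end{proof}

\begin{lem}\label{lem:icc}
The group $Q$ is a.a.s.\ ICC.
\end{lem}

\begin{proof}
Let $\eta=1/20C$ and $y\in\{y_1,y_2\}$. In this proof, \emph{close} means $O(\log n)$-close in $X$. We first make two observations about a line $\beta$.

The parameters at which $\beta$ is close to a coset $z\langle y\rangle$ have diameter less than $\eta n$. Otherwise $zyz^{-1}$, which moves such points by $O(\log n)$, would stabilise $\beta$ by Lemma~\ref{lem:overlap}. Then $y\in N$, contradicting \eqref{eq:inj}.

Now let $u$ be $\dx$-shortest in its coset $uN$, and let $\sigma$ be a translate of a geodesic from $1$ to $u$. The parameters at which $\beta$ is close to $\sigma$ have diameter at most $(1-1/3C)n$. Otherwise, by Lemma~\ref{lem:qg}, there are two such parameters $i$ and $i'=i+\lceil(1-1/3C)n\rceil$. The corresponding points of $\sigma$ are at distance at least $2n/3C-O(\log n)$. Since $\beta(i+n)\in N\beta(i)$, their images in $X/N$ are at distance at most $n/3C+O(\log n)$. This contradicts the choice of $u$.

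Suppose that the image of such a $u$ has a finite conjugacy class in $Q$. Then $w=uy^mu^{-1}y^{-m}$ lies in $N$ for arbitrarily large $m$. A geodesic from $1$ to $w$ lies in a bounded neighbourhood of four sets: two cosets of $\langle y\rangle$, and two translates of a geodesic from $1$ to $u$. For large $m$, the latter two are more than $2n$ apart. If $w\ne1$, the segment given by Lemma~\ref{lem:green} is therefore close to the union of the two cosets and just one of the two geodesics. This gives
$$(1-\eta)n\le2\eta n+(1-1/3C)n+3,$$
which is false. So $w=1$ and $u\in\langle y\rangle$. As this holds for both $y_1$ and $y_2$, we get $u=1$.
\end{proof}

\section{Quasi-isometries permute the lines}\label{sec:lift}
Fix $L\ge1$ and set $\lambda=4L^2$. A \emph{$\lambda$-equivalence} is a $\lambda$-Lipschitz map $F\colon G\to G$ for which there is a $\lambda$-Lipschitz map $F'$ such that $F'F$ and $FF'$ are within distance $\lambda$ of the identity. Here all distances are measured with $d$.

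\begin{lem}[Lifting]\label{lem:lift}
A.a.s.\ every $L$-quasi-isometry $f$ of $Q$ lifts to a $\lambda$-equivalence $F$ of $G$. Moreover, there is $\varphi\in\Aut(N)$ such that $F(ux)=\varphi(u)F(x)$ and $F'(ux)=\varphi^{-1}(u)F'(x)$ for all $u\in N$ and $x\in G$.
\end{lem}

\begin{proof}
Choose $f'$ with $ff'$ within $L$ of the identity. Both $f$ and $f'$ are $\lambda$-Lipschitz, and $f'f$ is within $\lambda$ of the identity. Fix a finite presentation of $G$ on $S$, including the relations that express inverses. By \eqref{eq:inj}, any element of $N$ whose length is bounded in terms of $L$ and this presentation is trivial.

For $\bar x\in Q$ and $s\in S$, let $\omega(\bar x,s)$ be the unique element of $B(\lambda)$ that maps to $f(\bar x)^{-1}f(\bar xs)$. Along a loop labelled by a defining relator of $G$, the product of these elements is a short element of $N$, hence trivial. So any choice of $F(1)$ over $f(1)$ extends to a $\lambda$-Lipschitz lift by the rule $F(xs)=F(x)\omega(\bar x,s)$, where $\bar x$ is the image of $x$. Every $\lambda$-Lipschitz lift obeys this rule. Applying this to $x\mapsto F(ux)$ gives a homomorphism $\varphi\colon N\to N$ with $F(ux)=\varphi(u)F(x)$.

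In the same way, lift $f'$ to $F'$, with homomorphism $\varphi'$, choosing $|F'F(1)|\le\lambda$. The element $x^{-1}F'F(x)$ is always congruent modulo $N$ to an element of $B(\lambda)$. If it lies in $B(\lambda)$, then the corresponding element at a neighbour of $x$ has length at most $\lambda^2+\lambda+1$, and so also lies in $B(\lambda)$. Thus $F'F$ is within $\lambda$ of the identity. The same argument applies to $FF'$, starting from the point $F(1)$, which is moved by at most $\lambda^2$. Finally, $\varphi'\varphi(u)x$ and $ux$ are within $2\lambda$ of each other, so they are equal. Likewise $\varphi\varphi'$ is the identity.
\end{proof}

\begin{prop}\label{prop:period}
There is a constant $D_0$ such that a.a.s.\ the following holds for all $F$ as in Lemma~\ref{lem:lift}. For each line $\alpha$, with period $u$, there is a line $\alpha'$ with period $\varphi(u)^{\pm1}$ and $d(F(\alpha),\alpha')\le D_0$.
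\end{prop}

\begin{proof}
Let $\eta=1/(100C^2\lambda)$. Join the points $F(\alpha(0)),\dots,F(\alpha(n))$ to get a path $p$ in $\Gamma$ of length at most $\lambda n$. Its endpoints differ by $\varphi(u)\ne1$. Lemma~\ref{lem:green} gives a line $\alpha'$, with period $u'$, and a segment of $\alpha'$ of length $\lceil(1-\eta)n\rceil$ close to a geodesic joining these endpoints. Apply Lemma~\ref{lem:track} to $p$ and the first $\lfloor\eta n\rfloor$ steps of this segment, and then to $p$ and its last $\lfloor\eta n\rfloor$ steps. We get a constant $D_0$ and parameters $i_0,i_1\in[0,n]$ and $j_0,j_1$ with
$$d\big(F(\alpha(i_a)),\alpha'(j_a)\big)\le D_0,\qquad|j_0+n-j_1|\le3\eta n.$$
Set $x=\alpha(i_0)$ and $v=\varphi^{-1}(u')$. Since $F(vx)=u'F(x)$ is within $3\eta n+2D_0$ of $F(\alpha(i_1))$, we have
\begin{equation}\label{eq:v}
d(vx,\alpha(i_1))\le4\lambda\eta n.
\end{equation}

Now apply Lemma~\ref{lem:green} to $v$ and $x$, obtaining a segment of a line $\beta$. By \eqref{eq:v} and slimness of triangles, each point of this segment is either $O(\log n)$-close to $\alpha[i_0,i_1]$ or within $5\lambda\eta n$ of $\alpha(i_1)$, in $X$. By \eqref{eq:qg}, the parameters of the second kind have diameter at most $11C\lambda\eta n$. So those of the first kind have diameter at least $(1-13C\lambda\eta)n\ge n/2$.

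Lemma~\ref{lem:overlap} gives $\beta=\alpha$, and then \eqref{eq:qg} gives $|i_1-i_0|\ge(1-14C\lambda\eta)n$. As $|i_1-i_0|\le n$, the point $\alpha(i_1)$ is within $14C\lambda\eta n$ of $u^{\pm1}x$ for one choice of sign. Together with \eqref{eq:v}, this yields
$$d(vx,u^{\pm1}x)\le18C\lambda\eta n<n/3C.$$
By \eqref{eq:inj}, $v=u^{\pm1}$.
\end{proof}

\begin{defn}
Let $F$ be a $\lambda$-equivalence and $\delta>0$. A \emph{$\delta$-shadow} of $F$ assigns to each translate $\alpha$ of $\gamma_1$ a line $\alpha'$, in such a way that $d(F(\alpha(i)),\alpha')\le\delta\log n$ for every regular $i$.
\end{defn}

\begin{prop}\label{prop:shadow}
For every $\delta\in(0,1)$, a.a.s.\ every $F$ as in Lemma~\ref{lem:lift} has a $\delta$-shadow.
\end{prop}

\begin{proof}
For each translate $\alpha$ of $\gamma_1$, choose $\alpha'$ as in Proposition~\ref{prop:period}. The set $Z=F'(\alpha')$ is invariant under the period of $\alpha$. Put $\lambda_1=6C^3\lambda^2$ and $D_1=\max\{\lambda D_0,D(\lambda_1)\}+\lambda$. Then
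$$P=\{i\in\Z:d(\alpha(i),Z)\le D_1\}$$
is non-empty and $n$-periodic.

Let $i,i'\in P$ with $i'-i\ge\log n$, and choose $j,j'$ such that $F'(\alpha'(j))$ and $F'(\alpha'(j'))$ are $D_1$-close to $\alpha(i)$ and $\alpha(i')$. Then $d(\alpha'(j),\alpha'(j'))\le\lambda(i'-i+2D_1)+2\lambda$, so \eqref{eq:qg} gives $|j-j'|\le3C^2\lambda(i'-i)$. Hence there is a path $p(i,i')$ in the $\lambda$-neighbourhood of $Z$, of length at most $3C^2\lambda^2(i'-i)$, whose endpoints are $D_1$-close to $\alpha(i)$ and $\alpha(i')$.

Consecutive elements $i<i'$ of $P$ differ by less than $4C^2\log n$. Otherwise, the endpoints of $q=\alpha[i+1,i'-1]$ would be at $\dx$-distance at least $(i'-i)/2C$. Lemma~\ref{lem:track}, applied to $p(i,i')$ and $q$ with the constant $\lambda_1$, would then produce an element of $P$ between $i$ and $i'$.

Now let $i$ be regular. Choose $i^-<i<i^+$ with $i^\pm\in P$ and $\log n\le|i^\pm-i|\le(4C^2+1)\log n$. Let $m=\lfloor\delta\log n/2\lambda\rfloor$ and $q=\alpha[i,i+m]$. By regularity, the endpoints of $q$ are at $\dx$-distance at least $m/2C$. By regularity and the Morse lemma, rescaled by $\sqrt{\log n}$, they are $O(\sqrt{\log n})$-close to a geodesic joining the endpoints of $p(i^-,i^+)$. This path has length $O(m)$, so Lemma~\ref{lem:track} gives $d(\alpha(i),Z)\le m+O(1)$. Applying $F$, we get $d(F(\alpha(i)),\alpha')\le\lambda m+O(1)\le\delta\log n$.
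\end{proof}

\section{Combinatorial rigidity}\label{sec:comb}
Write $\gamma=\gamma_1$ and $s_i=s^1_i$. For $x\in G$ and $1\le i\le n$, let
$$\alpha_{x,i}=x\gamma(i)^{-1}\gamma$$
be the translate of $\gamma$ that passes through $x$ at time $i$. The goal of this section is the following.

\begin{prop}\label{prop:pattern}
For every $\lambda$ there is $\delta\in(0,1)$ such that, for every $\eps>0$, the following holds a.a.s. For every $\lambda$-equivalence $F$, every $\delta$-shadow of $F$, and every $x\in G$, there is $g_x\in G$ such that $d(F(x),g_xx)=O(\log n)$ and $\alpha'_{x,i}=g_x\alpha_{x,i}$ for at least $(1-6\eps)n$ values of $i$.
\end{prop}

We need a concentration estimate that is strong enough to survive a union bound over $\exp(n^{0.9})$ cases.

\begin{lem}\label{lem:conc}
Fix $\eps>0$, and let $w=O(\log n)$ be a positive integer. Let $(\mathcal F_i)$ be a filtration, and let $E_i$ be events indexed by at most $n$ consecutive integers. Suppose that $E_i\in\mathcal F_{i+w}$ and $\Prob(E_i\mid\mathcal F_{i-w})\le p$, where $p\in[0,1]$. Then, for large $n$ independent of $p$, the probability that more than $(p+\eps)n$ of the events occur is at most $\exp(-n^{0.95})$.
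\end{lem}

\begin{proof}
Split the indices into residue classes modulo $2w$. Along each class, the indicators of the $E_i$, minus $p$, are supermartingale differences. By the Azuma--Hoeffding inequality, more than $(p+\eps/2)(n/2w+1)$ events in a class occur with probability at most $\exp(-\eps^2n/20w)$. Sum over the classes.
\end{proof}

\subsection{Tables and matches}
Choose $\delta_1\in(0,1/4)$ with $b^{8\delta_1}\kappa<1$, and set
$$t=\Big\lfloor\frac{3\log n}{4h}\Big\rfloor,\qquad m=\lfloor\delta_1t\rfloor.$$
Next choose $\delta\in(0,1)$ so small that, with $\rho=\delta\log n$ and $\Delta=b^{2\rho+2\lambda}$, we have
\begin{equation}\label{eq:delta}
\rho\le m,\qquad\Delta\le n^{1/10},\qquad\Delta\kappa^m\le n^{-\delta}
\end{equation}
for large $n$. Finally, let $W=\lceil C(\lambda t+2\rho+C\log n)\rceil$, so that $t\le W=O(\log n)$.

Let $A\subseteq B(t)$ be the set of elements $a$ such that
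\begin{enumerate}
\item[(A1)] $n^{-4/5}\le\mu^{*t}(a)\le n^{-7/10}$;
\item[(A2)] $|a^{-1}ua|>4m$ for every $u\in B(4m)-\{1\}$.
\end{enumerate}
By \eqref{eq:shannon}, condition (A1) holds with $\mu^{*t}$-probability tending to $1$. By \eqref{eq:gap}, condition (A2) fails with probability at most $b^{8m}\kappa^t$, which tends to $0$. Hence $\mu^{*t}(A)\to1$, while $|A|\le n^{4/5}$. The elements
$$a_i^\pm=\gamma(i,i\pm t)$$
are independent for each $i$, and both have law $\mu^{*t}$.

A \emph{table} is a map $\tau\colon A\to B(\lambda t)$ such that $d(a,a')\le\lambda d(\tau(a),\tau(a'))+2\lambda$ for all $a,a'\in A$. A $\lambda$-equivalence that fixes $1$ restricts to a table. The set of tables is not random, and its size is at most $b^{\lambda t|A|}\le\exp(n^{0.9})$. For each table, the set
$$T_\tau=\{(a,y):a\in A,\ y\in B(\rho)\,\tau(a)\,B(\rho)\}$$
has at most $\Delta$ points in each row and each column.

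\begin{defn}
A \emph{$\tau$-match} for $i$ is a tuple $(c,j,j^-,j^+)$ such that, for both signs, $|j^\pm-j|\le W$ and $(a_i^\pm,\gamma_c(j,j^\pm))\in T_\tau$. It is \emph{aligned} if $c=1$ and, after adding the same multiple of $n$ to $j,j^-,j^+$, we have $|j-i|\le m$ and $|j^\pm-(i\pm t)|\le m$.
\end{defn}

\begin{lem}\label{lem:aligned}
For every $\eps>0$, a.a.s.\ the following holds for every table $\tau$: at most $\eps n$ indices $i\in[1,n]$ have a $\tau$-match that is not aligned.
\end{lem}

\begin{proof}
Fix $\tau$. We discard the $O(\log n)$ indices outside $[6W,n-6W]$, and normalise matches so that $1\le j\le n$. Let $\mathcal F_i$ be generated by the steps of $r_2,\dots,r_k$, the steps $s_l$ with $|l|\le W$, and the steps $s_1,\dots,s_i$. There are three kinds of match.

\emph{Near matches: $c=1$ and $|j-i|\le2W$.} Suppose that, for both signs, the arcs $(1,i,i\pm t)$ and $(1,j,j^\pm)$ are $m$-close. Then $j$ is within $m$ of one of $i,i-t$, and also of one of $i,i+t$. Since $2m<t$, this forces $|j-i|\le m$, and then $|j^\pm-(i\pm t)|\le m$. So for a non-aligned tuple, one of the two pairs of arcs is not $m$-close. By Lemma~\ref{lem:fresh} and \eqref{eq:delta}, the probability that $i$ has a non-aligned near match is $O(W^3n^{-\delta})=o(1)$. This event lies in $\mathcal F_{i+3W}$ and is independent of $\mathcal F_{i-3W}$.

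\emph{Early matches: $c\ne1$, or $c=1$ and $j<i-2W$.} The elements $\gamma_c(j,j^\pm)$ are $\mathcal F_{i-W}$-measurable, whereas the pair $(a_i^-,a_i^+)$ is independent of $\mathcal F_{i-W}$. There are at most $kn(2W+1)^2$ tuples. Each is a match for at most $\Delta^2$ values of the pair in $A\times A$. By (A1), each of these values has probability at most $n^{-7/5}$. So the probability of an early match, conditional on $\mathcal F_{i-W}$, is at most
$$kn(2W+1)^2\Delta^2n^{-7/5}=O(W^2n^{-1/5})=o(1).$$
This event lies in $\mathcal F_{i+W}$.

\emph{Late matches: $c=1$ and $j>i+2W$.} These are treated like early matches, exposing the steps of $r_1$ in the opposite order.

By Lemma~\ref{lem:conc}, the conclusion fails for $\tau$ with probability at most $3\exp(-n^{0.95})$. Now sum over all tables.
\end{proof}

\subsection{From matches to a single translation}
A \emph{colouring} is a map $\chi\colon G\to B(2m)\cup\{*\}$ that equals $*$ outside $A$. For $g\in B(2m)$, let $\nu_\chi(g)=\mu^{*t}(\chi^{-1}(g))$.

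\begin{lem}\label{lem:colour}
For every $\eps>0$, a.a.s.\ the following holds for every colouring $\chi$. If $\chi(a_i^-)=\chi(a_i^+)\ne*$ for at least $(1-2\eps)n$ indices $i\in[1,n]$, then there is $g\in B(2m)$ such that $\chi(a_i^+)=g$ for at least $(1-4\eps)n$ indices.
\end{lem}

\begin{proof}
For each $\chi$, fix a colour $g\in B(2m)$ that maximises $\nu_\chi$. The event $\chi(a_i^-)=\chi(a_i^+)\ne*$ has probability $\sum_{g'}\nu_\chi(g')^2\le\nu_\chi(g)$. The event $\chi(a_i^+)\ne g$ has probability $1-\nu_\chi(g)$. Both depend only on the steps within $t$ of $i$, so Lemma~\ref{lem:conc} applies after discarding $O(\log n)$ indices. There are at most $\exp(n^{0.9})$ colourings. Hence a.a.s., for all $\chi$, these events occur for at most $(\nu_\chi(g)+\eps)n$ and $(1-\nu_\chi(g)+\eps)n$ indices, respectively. The hypothesis and the first bound give $\nu_\chi(g)\ge1-3\eps$. The second bound then gives the conclusion.
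\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
By Markov's inequality, a.a.s.\ all but $\eps n$ indices $i$ are such that $i$ and $i\pm t$ are regular and $a_i^\pm\in A$. Assume this, together with the conclusions of Lemmas~\ref{lem:qg}, \ref{lem:aligned}, and~\ref{lem:colour}. None of these events refers to $F$.

Replace $F$ by $y\mapsto F(x)^{-1}F(xy)$, and the shadow by $\alpha\mapsto F(x)^{-1}(x\alpha)'$. This reduces the statement to the case $x=F(x)=1$. Let $\tau$ be the restriction of $F$ to $A$. Call $i$ \emph{good} if it has the properties above and all its $\tau$-matches are aligned. At least $(1-2\eps)n$ indices are good.

Let $i$ be good, and write $\alpha'=\alpha'_{1,i}$ as a translate of some $\gamma_c$. The line $\alpha_{1,i}$ passes through $1$ and $a_i^\pm$ at regular times. So there are parameters $j,j^\pm$ with
$$|\alpha'(j)|\le\rho,\qquad d(\alpha'(j^\pm),\tau(a_i^\pm))\le\rho.$$
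By \eqref{eq:qg} we have $|j^\pm-j|\le W$. Thus $(c,j,j^-,j^+)$ is a $\tau$-match for $i$, and it must be aligned. Parametrise $\alpha'$ accordingly, and put $g_i=\alpha'(i)$. Since $c=1$ and $\rho\le m$, we get
\begin{equation}\label{eq:gi}
\alpha'=g_i\alpha_{1,i},\qquad|g_i|\le2m,\qquad d(g_ia_i^\pm,\tau(a_i^\pm))\le2m.
\end{equation}

By (A2), for each $a\in A$ there is at most one $g\in B(2m)$ with $d(ga,\tau(a))\le2m$. Let $\chi(a)$ be this element if it exists, and $*$ otherwise. By \eqref{eq:gi}, $\chi(a_i^-)=\chi(a_i^+)=g_i$ for all good $i$. Lemma~\ref{lem:colour} now gives $g\in B(2m)$ such that $g_i=g$ for at least $(1-6\eps)n$ good indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:few}]
Let $\lambda=4L^2$, take $\delta$ from Proposition~\ref{prop:pattern}, and let $\eps=\min_{s\in S}\mu(s)/30$. A.a.s.\ each $s\in S$ occurs at least $\mu(s)n/2>12\eps n$ times among the steps of $r_1$.

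Let $f$ be an $L$-quasi-isometry of $Q$. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:shadow}, it has a lift $F$ with a $\delta$-shadow. Let $g_x$ be the elements given by Proposition~\ref{prop:pattern}. Fix $x\in G$ and $s\in S$. Whenever $s_{i+1}=s$, we have $\alpha_{x,i}=\alpha_{xs,i+1}$. So one of these lines $\alpha$ satisfies $g_x\alpha=\alpha'=g_{xs}\alpha$. The element $g_x^{-1}g_{xs}$ stabilises a line, so it lies in $N$. It moves $x$ by $O(\log n)$, so it is trivial by \eqref{eq:inj}. Hence $g_x=g$ does not depend on $x$, and $H=g^{-1}F$ is at finite distance from the identity.

It remains to bound this distance independently of $n$ and $k$. For $a=1,2$, the image $H(x\langle y_a\rangle)$ is a quasigeodesic in $\Gamma$ whose constants depend only on $\lambda$ and $y_a$. It lies at finite Hausdorff distance from the Morse quasigeodesic $x\langle y_a\rangle$, and therefore within a distance $R_1$ that depends only on $\lambda$, $G$, and $S$. So $x^{-1}H(x)$ lies in the $R_1$-neighbourhoods of both $\langle y_1\rangle$ and $\langle y_2\rangle$. These subgroups intersect trivially, so the two neighbourhoods have finite intersection, contained in some ball $B(R)$. Thus $f$ is within distance $R$ of left multiplication by the image of $g$.
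\end{proof}

\section{Quasi-isometric and algebraic rigidity}\label{sec:limit}

\subsection{An open condition}
For a positive integer $L$, call a marked group \emph{$L$-rigid} if:
\begin{enumerate}
\item[(R1)] there is $R$ such that each of its $L$-quasi-isometries is within distance $R$ of a left multiplication;
\item[(R2)] every non-trivial element of length at most $L$ has at least $L$ conjugates.
\end{enumerate}
An infinite marked group is strongly rigid exactly when it is $L$-rigid for arbitrarily large $L$.

\begin{lem}\label{lem:open}
If a marked group $Q$ is ICC and $L$-rigid, then all marked groups sufficiently close to $Q$ are $L$-rigid.
\end{lem}

\begin{proof}
Condition (R2) is witnessed in a finite ball, so it is open. Let $R$ be given by (R1). Since $Q$ is ICC, there is $\rho$ such that for every $u\in B(2R)-\{1\}$ some $y\in B(\rho)$ satisfies $|y^{-1}uy|>2R$. This also holds in all nearby groups.

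We claim that the following holds in every $Q'$ close enough to $Q$. For each $L$-quasi-isometry $f$ of $Q'$ and each $x\in Q'$, there is $g_x$ with $d(f(z),g_xz)\le R$ for all $z\in xB(\rho+1)$. Otherwise there are groups $Q_j\to Q$ with counterexamples $f_j,x_j$. Composing with left multiplications, we may assume that $x_j=f_j(x_j)=1$. Each ball of $Q_j$ is eventually identified with the corresponding ball of $Q$, so a subsequence of $(f_j)$ converges pointwise to a map $f\colon Q\to Q$.

The map $f$ is an $(L,L)$-quasi-isometric embedding. Its image is $L$-dense, because any point that $f_j$ sends $L$-close to $y$ has length at most $L(|y|+2L)$. So $f$ is within $R$ of left multiplication by some $g\in B(R)$. For large $j$, the same holds for $f_j$ on $B(\rho+1)$. This contradiction proves the claim.

If $x,x'\in Q'$ are adjacent, then $u=x^{-1}g_x^{-1}g_{x'}x$ satisfies $|y^{-1}uy|\le2R$ for all $y\in B(\rho)$. Hence $u=1$. So $g_x$ does not depend on $x$, and $Q'$ satisfies (R1).
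\end{proof}

The next proposition summarises what we know about random quotients. The only additional input is the theorem of \cite{ABMNR} that a random quotient of an acylindrically hyperbolic group is a.a.s.\ acylindrically hyperbolic. It applies to a class of measures that includes the admissible ones.

\begin{prop}\label{prop:step}
Let $H\in\mathcal{AH}_0$, and let $\mu$ be an admissible measure whose support consists of the marked generators and their inverses. For all $L$ and $\rho$, a random quotient $H/N_n$ a.a.s.\ belongs to $\mathcal{AH}_0$ and is ICC and $L$-rigid, while $N_n\ne\{1\}$ and $N_n\cap B(\rho)=\{1\}$.
\end{prop}

\begin{proof}
Combine the theorem just quoted with Theorem~\ref{thmintro:few}, Lemma~\ref{lem:icc}, \eqref{eq:qg}, and \eqref{eq:inj}.
\end{proof}

\subsection{Consequences of strong rigidity}
The following deductions are standard; compare \cite{Sch95,Man}.

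\begin{lem}\label{lem:conseq}
Let $Q$ be strongly rigid.
\begin{enumerate}
\item The natural maps from $Q$ to $\QI(Q)$, $\Aut(Q)$, and $\Comm(Q)$ are isomorphisms. In particular, quasi-isometric strongly rigid groups are isomorphic.
\item Every finitely generated group $H$ quasi-isometric to $Q$ has a homomorphism to $Q$ with finite kernel and finite-index image.
\end{enumerate}
\end{lem}

\begin{proof}
Left multiplications by $g$ and $g'$ are at finite distance exactly when $g^{-1}g'$ has a finite conjugacy class. So $Q\to\QI(Q)$ is an isomorphism. An isomorphism $\varphi$ between finite-index subgroups extends to a quasi-isometry, which is at finite distance from left multiplication by some $g$. For $z$ in its domain, the identity $\varphi(zx)=\varphi(z)\varphi(x)$ shows that left multiplications by $gz$ and $\varphi(z)g$ are at finite distance. So $\varphi(z)=gzg^{-1}$. The element $g$ is unique, since finite-index subgroups of an ICC group have trivial centraliser. This proves (1).

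For (2), let $\psi\colon H\to Q$ be a quasi-isometry with quasi-inverse $\psi'$. The maps $x\mapsto\psi(z\psi'(x))$, for $z\in H$, are quasi-isometries with uniform constants. Each is uniformly close to left multiplication by a unique element $\theta(z)$, and $\theta$ is a homomorphism. Evaluating at $\psi(1)$ shows that $\theta$ is at finite distance from $\psi$. Hence it has finite kernel and finite-index image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:sparse}]
Suppose first that $G$ has no non-trivial finite normal subgroup, and mark all its quotients by $S$. Let $\mathcal Q(n)$ be the finite set of groups in $\mathcal{AH}_0$ of the form $G/\ncl{\mathcal R}$ with $\mathcal R\subseteq B(n)$. They are all ICC. By Lemma~\ref{lem:open}, there is a non-decreasing function $\rho(n)\ge n$ with the following property. If $H\in\mathcal Q(n)$ is $L$-rigid for some $L\le n$, then so is every quotient of $H$ whose kernel meets the ball of radius $\rho(n)$ trivially.

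By Proposition~\ref{prop:step}, we can choose $\Phi(n)\ge2n$ so that the following holds for all $H\in\mathcal Q(n)$ and all $n'\ge\Phi(n)$. With probability at least $1-1/n$, the quotient of $H$ by one random relator of length $n'$ lies in $\mathcal{AH}_0$, is $n$-rigid, and has kernel meeting the ball of radius $\rho(n)$ trivially.

Let $G_j=G/\ncl{r_1,\dots,r_j}$. Then $G_1\in\mathcal Q(n_1)$ with probability $1-o(1)$ as $n_1\to\infty$. We now condition successively on $r_1,r_2,\dots$. With probability at least
$$1-o(1)-\sum_j1/n_j\ge1-o(1)-2/n_1,$$
the following holds for all $j\ge1$: the group $G_{j+1}$ lies in $\mathcal Q(n_{j+1})$ and is $n_j$-rigid, and the kernel of $G_j\to G_{j+1}$ meets the ball of radius $\rho(n_j)$ trivially.

On this event, the kernel of $G_j\to Q$ also meets the ball of radius $\rho(n_j)$ trivially, because $\rho$ is non-decreasing. So $Q$ is non-trivial, and it is $n_j$-rigid for every $j$. Hence it is ICC, infinite, and strongly rigid. Lemma~\ref{lem:conseq} gives the remaining assertions.

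In general, $G$ has a maximal finite normal subgroup $K$ \cite[Theorem 6.14]{DGO}, and $G/K$ is finitely presented and acylindrically hyperbolic, with no non-trivial finite normal subgroup \cite[Lemma 5.10]{Hul}. The group $Q$ maps with finite kernel onto the corresponding quotient of $G/K$. This map is a quasi-isometry and intertwines left multiplications, so (1) and (2) pass to $Q$.
\end{proof}

\section{Generic groups and examples}\label{sec:generic}
Call a non-empty set $\mathcal K\subseteq\mathcal{AH}_0$ \emph{stable} if, for each $H\in\mathcal K$, a random quotient of $H$ a.a.s.\ lies in $\mathcal K$. Here we use one relator and the uniform measure on the marked generators and their inverses. By Proposition~\ref{prop:step}, the set $\mathcal{AH}_0$ is stable, and so is the set of quotients of a given marked group that lie in $\mathcal{AH}_0$, if it is non-empty. The set $\mathcal H_0$ is stable as well, because random quotients of non-elementary hyperbolic groups are a.a.s.\ hyperbolic \cite{ABMNR}. Theorem~\ref{thmintro:generic} is therefore a special case of the following.

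\begin{thm}\label{thm:generic}
If $\mathcal K$ is stable, then strongly rigid groups are comeagre in its closure $\overline{\mathcal K}$. Every comeagre subset of $\overline{\mathcal K}$ contains $2^{\aleph_0}$ pairwise non-quasi-isometric strongly rigid groups.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:step}, each $H\in\mathcal K$ is a limit of proper quotients that lie in $\mathcal K$ and are ICC and $L$-rigid. By Lemma~\ref{lem:open}, the $L$-rigid groups therefore contain a dense open subset of $\overline{\mathcal K}$. A limit of infinite groups is infinite, so intersecting over all $L$ gives the first assertion.

The same argument shows that the compact space $\overline{\mathcal K}$ has no isolated points. Hence its comeagre subsets have cardinality $2^{\aleph_0}$. A group has only countably many markings, and quasi-isometric strongly rigid groups are isomorphic by Lemma~\ref{lem:conseq}.
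\end{proof}

\begin{proof}[Proof of Corollary~\ref{corintro:examples}]
(1) After dividing by the maximal finite normal subgroup, we may assume that the given group $G$ lies in $\mathcal{AH}_0$. Let $\mathcal K$ be the set of its quotients in $\mathcal{AH}_0$. Every group in $\overline{\mathcal K}$ is a quotient of $G$. For a word $w$ in the generators, the set of marked groups in which $w$ either is trivial or normally generates the group is open. By Theorem~\ref{thm:generic}, it suffices to show that this set is dense in $\overline{\mathcal K}$.

Let $H\in\mathcal K$, and suppose that $M=\ncl{w}$ is non-trivial in $H$. Then $M$ is infinite, so it acts non-elementarily on the hyperbolic Cayley graph of $H$ \cite[Lemma 7.1]{Osi16}. It normalises a unique maximal finite subgroup \cite[Lemma 5.5]{Hul}, which is normal in $H$ and hence trivial. These two properties say that $M$ is \emph{suitable} in the sense of Hull.

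Hull's small cancellation theorem \cite[Theorem 1.5]{Hul} provides an acylindrically hyperbolic quotient of $H$, injective on any prescribed ball, in which the image of $M$ is suitable and contains the images of finitely many prescribed elements. The construction adds one relator for each of these elements. Taking them to be the generators, we get a group in $\mathcal K$, arbitrarily close to $H$, that is normally generated by $w$.

(2) A generic group in $\overline{\mathcal H_0}$ is a torsion group and a quotient of every non-elementary hyperbolic group \cite[Section 4]{MOW}. Some of the latter have property (T), which passes to quotients. Apply Theorem~\ref{thm:generic}.
\end{proof}

\section{Are finitely many relators enough?}\label{sec:questions}
Our argument needs $n$ to be large compared with $L$, both to lift a quasi-isometry and to count tables. For mapping class groups of surfaces of complexity at least $4$, this restriction can be removed by using flats \cite{Man}.

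\begin{questintro}
For $G$ and $\mu$ as in Theorem~\ref{thmintro:few}, is $G/N_n$ always a.a.s.\ strongly rigid?
\end{questintro}

Within the proof of Theorem~\ref{thmintro:few}, finite presentability is used only in Lemma~\ref{lem:lift}. Without it, a quasi-isometry might exchange the random relators with long relators of $G$.

\begin{questintro}
Does Theorem~\ref{thmintro:sparse} hold for all finitely generated acylindrically hyperbolic groups?
\end{questintro}

\end{document}
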